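\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\LL{\mathbb{L}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\title{The Analytic Bootstrap and the TBA Conjecture\\ for Stokes Multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $y''=\eta^2P(x)y$, where $P$ is a polynomial with simple
zeros, and ask whether its Stokes multipliers can be recovered from their
functional relation and their classical limit. Gaiotto conjectured that they
are given by a system of nonlinear integral equations, the TBA equations. We
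prove that, in every degree and every chamber, this system (with the principal
logarithm) has at most one solution, and that a solution always yields the
Stokes multipliers. We also prove that the conjecture is false: in every large
degree there is an open set of polynomials for which the formula fails and the
system has no solution. Finally we give a characterization valid for all $P$.
The Stokes multiplier is determined by the functional relation, its value at
$\eta=0$, its classical limit and one scalar sum rule.
\end{abstract}

\section{Introduction}

Sibuya's theory \cite{Sib} attaches to a Schr\"odinger equation with polynomial
potential a finite set of entire functions of the coefficients, the Stokes
multipliers, and shows that they obey a closed functional relation. These
functions encode the spectra of the anharmonic oscillators, both self-adjoint
and $PT$-symmetric. Delabaere and Rasoamanana \cite{DR} extended the relation to
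potentials $P(x)/x^2$, and used it to compute the multipliers in cases that
reduce to the Bessel or Whittaker equation. In the first case beyond these,
they found that their functional equation has an infinite-dimensional space of
solutions. They left the WKB asymptotics to a sequel.

Do the functional relation and the WKB asymptotics, taken together, determine
the multipliers? This is the ``analytic bootstrap'' of Voros \cite{Vo}. For
homogeneous potentials, Dorey and Tateo \cite{DT} connected it with the integral
equations of the thermodynamic Bethe ansatz (TBA). Building on \cite{GMN},
Gaiotto \cite{Ga} conjectured that the Stokes data of a general potential solve
a TBA system whose only inputs are the classical periods and the saddle
connections. Ito, Mari\~no and Shu \cite{IMS} developed these equations for
arbitrary polynomials, and Ito and Shu \cite{IS} did so for the potentials of
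\cite{DR}. Numerical tests support the conjecture \cite{IMS,DN}.

Less has been proved. Allegretti \cite{Al}, and Bridgeland and Masoero \cite{BM}
in the cubic case, showed that Stokes data give meromorphic solutions of the
underlying Riemann--Hilbert problem, formulated in \cite{Br}. This leaves open
both the absence of poles, which the integral equations require, and
uniqueness. Existence and uniqueness are known for real systems attached to
homogeneous potentials \cite{Av,HR}. For such potentials, the other solutions of
the functional relations are expected to come from apparent singularities
\cite{BLZ}; see \cite{CM} for large momentum, \cite{MR} for the harmonic case,
and \cite{GLW} for a similar proposal concerning other potentials.

In this article we consider the equation
$$
\frac{d^2y}{dx^2}=\eta^2P(x)\,y,\qquad P(x)=x^d+a_2x^{d-2}+\dots+a_d,
\leqno{(\mathfrak E)}
$$
where $d\ge2$, $\eta=1/\hbar$, and $P$ has simple zeros. We prove three results.
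\begin{itemize}
\item Every solution of the TBA equations, with the principal branch of the
logarithm, gives the Stokes data of $(\mathfrak E)$. In particular there is at
most one solution (theorem \ref{thmA}).
\item For every large $d$ and an open set of $P$, the Stokes data do not satisfy
the TBA equations, and these equations have no solution (theorem \ref{thmB}).
\item For every $P$, each solution of Sibuya's relation with the correct
behaviour at $\eta=0$ and the correct classical limit comes from adding apparent
singularities to $(\mathfrak E)$. One scalar sum rule excludes them, and so
characterizes the Stokes multiplier (theorem \ref{thmC}).
\end{itemize}
We do not determine the smallest degree in which the conjecture fails, and we do
not treat the additional regular singular point of \cite{DR}.

Section \ref{s2} collects the facts we need from Sibuya's theory and from WKB
analysis. Section \ref{s3} presents the integral equations and states the first
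two theorems. In section \ref{s4} we analyse the solutions of the functional
relation. One step there is a Marchenko equation, a tool which Fioravanti and
Rossi \cite{FR} have used to pass from functional relations to differential
equations. Section \ref{s5} deduces theorem \ref{thmA} by means of the
dilogarithm computation familiar from TBA theory \cite{Za}. The counterexample
is built in section \ref{s6}. An appendix contains a dilogarithm identity and an
example.

\section{Solutions of $(\mathfrak E)$ at infinity: WKB asymptotics}\label{s2}

\subsection{The Stokes multiplier}

\begin{notation}
We put $m=d+2$. The parameter $\eta$ lies on the universal covering $\LL$ of
$\C^\star$. Limits as $\eta\to0$ or $\eta\to\infty$ are uniform for bounded
$\arg\eta$. For large $x$ we take $P^{1/4}\sim x^{d/4}$, we let
$z(x)\sim\frac2m x^{m/2}$ be the termwise primitive of the expansion of
$\sqrt P$, and we let $b$ be the coefficient of $1/x$ in that expansion.
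\end{notation}

By \cite{Sib} (see also \cite[\S2]{DR}), there is a unique solution with
$$Y(x,\eta)\sim P^{-1/4}e^{-\eta z},\qquad x\to\infty,\quad|\arg\eta z|<3\pi/2 .$$
With $u=\eta^{2/m}$, the function $u^{-d/4-b\eta}Y$ is entire in $x$, $u$ and
the $a_j$. The solution $Y_k(x,\eta)=i^{-k}Y(x,e^{i\pi k}\eta)$ is subdominant in
the direction $\arg\eta z=-k\pi$, which we call direction $k$. One has
$W(Y_k,Y_{k+1})=-2i\eta$, and
\begin{equation}\label{rec}
Y_{k-1}+Y_{k+1}=T(e^{i\pi k}\eta)\,Y_k,
\end{equation}
\begin{equation}\label{per}
Y_{k+m}=-e^{(-1)^k2\pi ib\eta}\,Y_k .
\end{equation}
The function $T$ is the \emph{Stokes multiplier}. It differs from Sibuya's by an
elementary factor. Given (\ref{rec}), property (\ref{per}) is equivalent to
Sibuya's functional relation
\begin{equation}\label{func}
\prod_{k=0}^{m-1}\begin{pmatrix}T(e^{i\pi k}\eta)&-1\\1&0\end{pmatrix}
=-\begin{pmatrix}e^{2\pi ib\eta}&0\\0&e^{-2\pi ib\eta}\end{pmatrix}.
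\end{equation}
At $u=0$ the rescaled equation is of Bessel type, which gives
\begin{equation}\label{zero}
\lim_{\eta\to0}T(\eta)=2\cos(\pi/m).
\end{equation}

\begin{notation}
We write $[j,k]=W(Y_j,Y_k)/(-2i\eta)$. More generally, let $\widetilde T$ be
holomorphic on $\LL$, and let $v_k\in\C^2$ solve (\ref{rec}) with $\widetilde T$
in place of $T$ and $\det(v_0,v_1)=1$. We then put
$[j,k]^\sim=\det(v_j,v_k)$. A tilde marks any quantity built from these
brackets.
\end{notation}

\subsection{Strips and triangulations}\label{strips}

We recall the standard geometry, see \cite{BS,GMN,IN}. A \emph{trajectory} for
$\eta$ is a curve along which $\eta^2P\,dx^2>0$. A \emph{saddle connection} is a
trajectory, for some $\eta$, that joins two zeros of $P$. There are finitely many.

Let $\Lambda\simeq\mathbb Z^{d-1}$ be the first homology of the affine curve on
which $\sqrt P$ is single-valued, and let $Z_\gamma=\oint_\gamma\sqrt P\,dx$. The
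periods of a basis of $\Lambda$ are local coordinates on the space of
polynomials $P$. Each saddle connection lifts to two classes $\pm\mu$. We call
$\mathcal S$ the set of these classes and put
$\ell_\mu=\{\eta:\eta Z_\mu<0\}$. The rays $\ell_\mu$ divide the $\eta$-plane,
and $\LL$, into \emph{WKB sectors}.

For $\eta$ in a WKB sector, the trajectories fill $m$ half-planes and $d-1$
strips. These are the sides and the diagonals of a triangulation of the $m$-gon
whose vertices are the directions $k\bmod m$. Each triangle contains one zero of
$P$. Each strip $e$ is crossed by a saddle connection, whose class $\gamma_e$ we
orient by $\im(\eta Z_{\gamma_e})>0$. The $\gamma_e$ form a basis of $\Lambda$.

Let $j_0<j_1<j_2<j_3<j_0+m$ be the quadrilateral with diagonal $e=(j_0,j_2)$. We
define the cross ratio
$$X_e=\frac{[j_0,j_1]\,[j_2,j_3]}{[j_1,j_2]\,[j_0,j_3]} .$$
We fix the sign of the intersection form so that
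$\langle\gamma_e,\gamma_f\rangle$ equals $1$ if $f$ occurs in the numerator,
$-1$ if it occurs in the denominator, and $0$ otherwise.

We call $P$ \emph{generic} if two saddle connections for the same $\eta$ never
share an endpoint. Generic polynomials form a dense open set, whose components
are the \emph{chambers}. For generic $P$, one has $\langle\mu,\nu\rangle=0$
whenever $\ell_\mu=\pm\ell_\nu$. When $\arg\eta$ increases through a ray, each
class $\mu$ of this ray equals some $\gamma_e$ before the crossing, and $e$ is
replaced by $e'=(j_1,j_3)$. At the crossing, the sides $f=(j_1,j_2)$ and
$g=(j_0,j_3)$ run along the saddle connection. The basis changes by
\begin{equation}\label{mut}
\gamma_{e'}=-\mu,\qquad\gamma_f\mapsto\gamma_f+\mu,\qquad
\gamma_g\mapsto\gamma_g+\mu ,
\end{equation}
where sides of the $m$-gon are omitted.

\subsection{Jost functions}

We shall also meet the equation
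$$
y''=\bigl(\eta^2P(x)+t(x)\bigr)y .\leqno{(\mathfrak E_t)}
$$
We call $t$ \emph{apparent} if it is rational, independent of $\eta$, of order
$O(x^{-3})$ at infinity, and if for large $\eta$ all solutions of
$(\mathfrak E_t)$ are meromorphic in $\C$. The definitions of $Y_k$, $T$ and
$[j,k]$ then carry over. The function $P^{1/4}y$ satisfies
$\psi_{zz}=(\eta^2+U)\psi$, where
\begin{equation}\label{U}
U=\frac tP+\frac{P''}{4P^2}-\frac{5P'^2}{16P^3},\qquad
\lim_{x\to\infty}z^2U=U_\infty:=\frac1{m^2}-\frac14 .
\end{equation}

\begin{lem}\label{wkb}
Let $t$ be apparent, for instance $t=0$. Let $e=(j,k)$, with $0<k-j<m$, be a
diagonal for a WKB sector $\Delta$. Then $[j,k]=e^{\eta\zeta_{jk}}J_e(\eta)$,
where $\zeta_{jk}$ is a constant independent of $t$ and
\begin{equation}\label{jost}
J_e=1+\frac1{2\eta}\int_eU\,dz+O(\eta^{-2})
\end{equation}
in a sector slightly wider than $\Delta$ on both sides. The integral is taken
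along a trajectory of the strip, with $\eta\,dz>0$. For $t=0$ the estimate is
locally uniform in $P$, and $\zeta_{jk}$ is holomorphic in $P$. Moreover,
\begin{equation}\label{cross}
X_e=e^{\eta Z_{\gamma_e}}\prod_fJ_f^{\langle\gamma_e,\gamma_f\rangle}.
\end{equation}
\end{lem}

\begin{proof}
Take $\eta_0\in\Delta$ and a trajectory for $\eta_0$ in the strip that avoids
the poles of $t$. The function $U$ is integrable along it. For
$\re(\eta/\eta_0)>0$, the usual Volterra equation \cite{Ol} gives solutions
asymptotic to $e^{\mp\eta z}$ at the two ends. We write their Wronskian as
$2\eta J_e$; the first iteration gives (\ref{jost}). Finitely many such
half-planes cover a wider sector.

These two solutions are multiples of $P^{1/4}Y_j$ and $P^{1/4}Y_k$. To find the
factors, continue $P^{-1/4}$ and $z$ from direction $j$ to direction $k$, first
along a large arc and then along the trajectory. The two paths enclose $k-j-1$
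zeros. The two values of $P^{-1/4}$ therefore have ratio $i^{k-j-1}$, which
cancels the powers of $i$ in the definition of $[j,k]$. The two values of $z$
agree up to sign and an additive constant, which produces $\zeta_{jk}$.

In $X_e$ the four constants add up to the period of a loop around the two zeros
of the quadrilateral, that is, to $\pm Z_{\gamma_e}$; cf.\ \cite{GMN,IN}. The
sign depends only on the orientation conventions. For $P=x^2+1$ and $\eta>0$,
formula (\ref{per}) gives $X_e=1/[0,3]=e^{i\pi\eta}$, while
$Z_{\gamma_e}=i\pi$. So the sign is $+$.
\end{proof}

We put $J=1$ for the sides of the $m$-gon. Let $P$ be generic, and consider a
flip as in (\ref{mut}). The Pl\"ucker identity gives
$[j_0,j_2][j_1,j_3]=[j_1,j_2][j_0,j_3](1+X_e)$. Since $X_e\to0$ along
$\ell_\mu$, the exponential factors on the two sides agree. We recover the jump
formula of \cite{Vo,DDP}:
\begin{equation}\label{ptolemy}
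J_eJ_{e'}=J_fJ_g\,(1+X_\mu),\qquad X_\mu:=X_e .
\end{equation}

\section{The integral equations}\label{s3}

In this section $P$ is generic. In each WKB sector we collect the Jost functions
into the vector $w=\sum_e\gamma_e\log J_e\in\Lambda\otimes\C$, at first for large
$\eta$. It is odd in $\eta$, and (\ref{cross}) reads
\begin{equation}\label{formula}
X_e=\exp\bigl(\eta Z_{\gamma_e}+\langle\gamma_e,w\rangle\bigr).
\end{equation}
By (\ref{mut}), the relations (\ref{ptolemy}) say that, as $\arg\eta$ increases
through a ray $\ell$,
\begin{equation}\label{jump}
w^+-w^-=-\sum_{\ell_\mu=\ell}\mu\,\log(1+X_\mu).
\end{equation}
This suggests the \emph{TBA equations}
\begin{equation}\label{tba}
\left\{
\begin{aligned}
w(\eta)&=-\frac1{2\pi i}\sum_{\mu\in\mathcal S}\mu\int_{\ell_\mu}
\frac{\eta}{\xi^2-\eta^2}\,\log\bigl(1+e^{\chi_\mu(\xi)}\bigr)\,d\xi,\\
\chi_\mu(\eta)&=\eta Z_\mu+\langle\mu,w(\eta)\rangle,\qquad\eta\in\ell_\mu .
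\end{aligned}\right.
\end{equation}
The rays are oriented outwards. The terms that are singular on $\ell_\mu$ drop
out of the second line. Once the contributions of $\mu$ and $-\mu$ are combined,
these are the equations of \cite{Ga,IMS,DN}. The conjecture asserts that
(\ref{tba}) and (\ref{formula}) give the cross ratios of $(\mathfrak E)$.

\begin{prop}
Suppose that no $J_e$ vanishes in its closed WKB sector. Then the Stokes data
satisfy (\ref{tba}), with the continuous logarithms that vanish at infinity.
\end{prop}

\begin{proof}
By (\ref{zero}), each $J_e$ has a nonzero limit at $0$. So
$\sum\gamma_e\log J_e$ is bounded, tends to $0$ at infinity, and has the jumps
(\ref{jump}). The integral in (\ref{tba}) has the same three properties. By
Liouville's theorem the two coincide.
\end{proof}

\begin{defn}
A \emph{solution} of (\ref{tba}) is a family of continuous functions $\chi_\mu$
on the rays $\ell_\mu$ such that $\chi_\mu(\xi)-\xi Z_\mu$ is bounded,
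$1+e^{\chi_\mu}$ stays in a compact subset of $\C\setminus(-\infty,0]$, and
(\ref{tba}) holds with the principal logarithm.
\end{defn}

\begin{thm}\label{thmA}
Let $P$ be generic, of any degree $d\ge2$. Let $(\chi_\mu)$ be a solution of
(\ref{tba}), and write $w=\sum w_e\gamma_e$ in each WKB sector. Then the Jost
functions of $(\mathfrak E)$ are $J_e=\exp w_e$ throughout the closed sector. In
particular (\ref{formula}) holds, and (\ref{tba}) has at most one solution.
\end{thm}

\begin{thm}\label{thmB}
There is $d_0$ such that, for every $d\ge d_0$, the following holds on a nonempty
open set of generic polynomials of degree $d$. One of the Jost functions
vanishes, and one of the cross ratios has a zero or a pole, at a point of its
closed WKB sector. Consequently:
\begin{enumerate}
\item the Stokes data are not given by (\ref{tba}) and (\ref{formula}), for any
continuous choice of the logarithms;
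\item the system (\ref{tba}) has no solution.
\end{enumerate}
\end{thm}

The proofs are given in sections \ref{s5} and \ref{s6}.

\begin{rem}
Solutions do exist in every degree. If all the zeros of $P$ are real, the kernel
is $1/(2\pi\cosh)$ in the variable $\log|\eta|$. Iteration from $e^{\chi}=0$ is
then increasing, and it is bounded by the constants (\ref{minimal}).
\end{rem}

\section{Solutions of the functional relation}\label{s4}

In this section $P$ need not be generic.

\subsection{The main characterization theorem}

\begin{defn}
A \emph{bootstrap solution} for $P$ is a holomorphic function $\widetilde T$ on
$\LL$ that satisfies (\ref{func}) and (\ref{zero}), and that has the correct
classical limit in the following sense. For every WKB sector and each of its
diagonals $e=(j,k)$,
$$\widetilde J_e:=e^{-\eta\zeta_{jk}}[j,k]^\sim=1+O(1/\eta)$$
in a slightly wider sector.
\end{defn}

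\begin{thm}\label{thmC}
Every bootstrap solution $\widetilde T$ is the Stokes multiplier of
$(\mathfrak E_t)$ for some apparent $t$. At each pole $p$ of $t$ one has
$t\sim\nu_p(\nu_p+1)(x-p)^{-2}$ with an integer $\nu_p\ge1$. In every WKB sector,
\begin{equation}\label{sum}
c(\widetilde T):=\frac6{\pi i}\lim_{\eta\to\infty}\eta\sum_eZ_{\gamma_e}
\log\widetilde J_e=\frac{d(d-1)}{d+2}-12\sum_p\kappa_p\,\nu_p(\nu_p+1),
\end{equation}
where $\kappa_p=2/3$ if $P(p)=0$ and $\kappa_p=1$ otherwise. In particular, the
Stokes multiplier of $(\mathfrak E)$ is the only bootstrap solution with
$c=d(d-1)/(d+2)$.
\end{thm}

We shall realize $\widetilde T$ by two differential equations. The first is
defined for all $x$ and large $\eta$, the second for large $x$ and all $\eta$.
Comparing them continues the second equation to the whole $x$-plane.

For a function $\phi(x,\eta)$ we write $\phi_k=i^{-k}\phi(x,e^{i\pi k}\eta)$, and
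we put $\lambda=\eta^2$. Every bracket is a Laurent polynomial in the brackets of
the sides and diagonals of a triangulation, up to an exponential factor. Hence
$\widetilde T$ is of exponential type for bounded $\arg\eta$.

\subsection{An equation for large $\eta$}

\begin{lem}\label{lift}
There are a family $Q=\lambda P+P_1+O(1/\lambda)$ of polynomials in $x$,
holomorphic for large $\lambda$, and a solution $\phi(x,\eta)$ of $y''=Qy$, with
the following properties. The $\phi_k$ satisfy (\ref{rec}) with $\widetilde T$ in
place of $T$, and $W(\phi_0,\phi_1)=-2i\eta$. Locally uniformly for large $x$,
\begin{equation}\label{lg}
\phi=P^{-1/4}e^{-\eta z}\bigl(1+O(1/\eta)\bigr),\qquad|\arg\eta z|\le\pi .
\end{equation}
\end{lem}

\begin{proof}
Fix a slightly widened WKB sector. For a polynomial $\widehat P$ near $P$, of the
same form, consider the equations
$$\eta^{-1}\log X_e(\eta;\widehat P)=\eta^{-1}\log\widetilde X_e(\eta),$$
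with the logarithms given by (\ref{cross}). The left side is
$Z_{\gamma_e}(\widehat P)+O(\eta^{-2})$, uniformly in $\widehat P$. The right
side is $Z_{\gamma_e}(P)+O(\eta^{-2})$. The periods are local coordinates, so for
large $\eta$ there is a unique solution $P_\eta$ in a fixed neighbourhood of $P$.
It is holomorphic in $\eta$, and $P_\eta=P+O(\eta^{-2})$.

The cross ratios of a triangulation determine the $m$ lines $\C v_k$ up to
$PGL_2$. Thus $P_\eta$ is the only polynomial within distance $|\eta|^{-3/2}$ of
$P$ whose lines $\C Y_k$ are equivalent to the lines $\C v_k$. (At this distance
the logarithms cannot differ by a nonzero multiple of $2\pi i$.) This description
does not involve the sector, and it is invariant under $\eta\mapsto e^{i\pi}\eta$.
So $P_\eta$ is a holomorphic function of $1/\lambda$ near $0$. We put
$Q=\lambda P_\eta$.

Let $Y_k$ now refer to $P_\eta$. There is a linear map, unique up to sign, which
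takes determinants to brackets and sends each $v_k$ to a multiple $h_kY_k$. Then
$h_kh_{k+1}=1$. Every triangulation has a diagonal of the form $(k-1,k+1)$, and
for it lemma \ref{wkb} gives
$$h_k^{-2}=\frac{[k-1,k+1]^\sim}{[k-1,k+1]}=1+O(1/\eta).$$
We choose the sign so that $h_0\to1$. By uniqueness,
$h_k(\eta)=h_0(e^{i\pi k}\eta)$. Hence $\phi=h_0Y_0$ satisfies the recursion and
has the stated Wronskian. Finally, (\ref{lg}) is the Liouville--Green estimate,
because replacing $P$ by $P_\eta$ changes $\eta z(x)$ by $O(1/\eta)$.
\end{proof}

\subsection{An equation for large $x$}

\begin{lem}\label{march}
For large $R$ there are a holomorphic function $t=o(x^{-2})$ on
$\{|x|>R,\ |\arg x|<2\pi\}$ and a solution $\psi(x,\eta)$ of $(\mathfrak E_t)$
there, holomorphic in $\eta\in\LL$, with the following properties. The $\psi_k$
satisfy (\ref{rec}) with $\widetilde T$ in place of $T$, and
\begin{equation}\label{lg2}
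\psi=P^{-1/4}e^{-\eta z}\bigl(1+O(1/\eta z)\bigr),\qquad|\arg\eta z|\le\pi .
\end{equation}
\end{lem}

\begin{proof}
Choose a ray on which $|\arg\xi z|\le\pi/4$, and consider on it the equation
\begin{equation}\label{marcheq}
f=1+\mathcal Kf,\qquad\mathcal Kf(\eta)=-\frac1{2\pi}\int_0^\infty
\frac{\widetilde T(\xi)e^{-2\xi z}f(\xi)}{\xi+\eta}\,d\xi .
\end{equation}
We use the norm $\|e^{-|\xi z|}f\|_{L^2}$. By Hilbert's inequality the kernel
$1/(\xi+\eta)$ has norm $\pi$ on $L^2$. Therefore
$$\|\mathcal K\|\le\tfrac12\sup_\xi|\widetilde T(\xi)|e^{-(\sqrt2-1)|\xi z|}.$$
By (\ref{zero}) and the exponential bound, the right side tends to
$\cos(\pi/m)<1$ as $z\to\infty$. So (\ref{marcheq}) has a unique solution for
large $z$, holomorphic in $z$.

The integral continues $f$ to all $\eta$ within an angle less than $\pi$ of the
ray. The continuation is $O(1+|\eta z|^{-1/2})$ and has finite norm on the other
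allowed rays. By Cauchy's theorem it solves the equation on them too, so $f$ does
not depend on the ray. Rescaling $\xi$ by $z$ gives $f=1+O(1/\eta z)$ for
$|\arg\eta z|\le\pi$. Plemelj's formula gives
$$f(e^{i\pi}\eta)-f(e^{-i\pi}\eta)=i\,\widetilde T(\eta)e^{-2\eta z}f(\eta).$$
This is the recursion for $\psi=P^{-1/4}e^{-\eta z}f$, and it continues $\psi$ to
all of $\LL$.

Put $f_1(z)=-\frac1{2\pi}\int\widetilde Te^{-2\xi z}f\,d\xi$ and
$D=\partial_z^2-2\eta\partial_z$. Differentiation under the integral gives
$D\mathcal Kf=\mathcal KDf-2f_1'$. By uniqueness, $Df=-2f_1'f$. So $\psi$ solves
$(\mathfrak E_t)$, where $t$ is defined by setting $U=-2f_1'$ in the first
formula of (\ref{U}).

After rescaling, $\mathcal K$ converges in norm, as $z\to\infty$, to the operator
with constant $\widetilde T=2\cos(\pi/m)$. For that operator the solution is
$$\sqrt{2\eta z/\pi}\;e^{\eta z}K_{1/m}(\eta z)=1+\frac{U_\infty}{2\eta z}+\cdots,$$
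by Cauchy's formula and the continuation formula for the Bessel function
$K_{1/m}$. Hence $zf_1\to U_\infty/2$. Cauchy's estimates give
$z^2U\to U_\infty$, which means that $t=o(x^{-2})$.
\end{proof}

\subsection{Continuation to the plane}

\begin{lem}\label{cont}
The function $t$ extends to an apparent function, and the Stokes multiplier of
$(\mathfrak E_t)$ is $\widetilde T$. The form $t\,dx/\sqrt P$ has no residue at
the points where $P\ne0$.
\end{lem}

\begin{proof}
Let $x$ be near a large point $x_0$, and let $\eta$ be large. Define
$\alpha,\beta$ by
\begin{equation}\label{gauge}
\psi_k=\alpha\phi_k+\beta\phi_k'
\end{equation}
for $k=0,1$. The two sequences obey the same recursion, so (\ref{gauge}) holds
for all $k$. Thus $\alpha$ and $\beta$ are functions of $x$ and $\lambda$. For
$-\pi\le\arg\eta z\le0$, Cramer's rule with (\ref{lg}) and (\ref{lg2}) gives
$\alpha=1+O(1/\eta)$ and $\beta=O(\eta^{-2})$. This range covers all arguments
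of $\lambda$. So $\alpha$ and $\beta$ are holomorphic at $\lambda=\infty$, with
$$\alpha=1+O(1/\lambda),\qquad\beta=\beta_1(x)/\lambda+O(\lambda^{-2}).$$
The matrix taking $(\phi,\phi')^{\mathsf T}$ to $(\psi,\psi')^{\mathsf T}$ is
$$A(x,\lambda)=\begin{pmatrix}\alpha&\beta\\\alpha'+\beta Q&\alpha+\beta'\end{pmatrix}.$$
It is holomorphic and unipotent at $\lambda=\infty$, hence invertible for
$|\lambda|\ge r$ when $r$ is large.

Let $G$ and $\widetilde G$ be the fundamental matrices of $y''=Qy$ and of
$(\mathfrak E_t)$ that equal the identity at $x_0$. Put
$H=G(x,\lambda)A(x_0,\lambda)^{-1}$. Then
$$A(x,\lambda)\,H(x,\lambda)=\widetilde G(x,\lambda).$$
Here $H$ is entire in $x$, while $\widetilde G$ is entire and invertible in
$\lambda$. For $x$ near $x_0$, this is a Birkhoff factorization of $H$ on the
circle $|\lambda|=r$ with zero partial indices.

Consequently $(\alpha,\beta)$ is the unique row that is holomorphic outside the
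circle, equals $(1,0)$ at infinity, and makes $(\alpha,\beta)H$ holomorphic
inside. This condition is a Toeplitz equation. Its operator is Fredholm, depends
holomorphically on $x\in\C$, and is invertible near $x_0$. By the analytic
Fredholm theorem, $\alpha$ and $\beta$ are meromorphic in $x\in\C$.

We insert (\ref{gauge}) into $(\mathfrak E_t)$, take the coefficient of $\phi$,
and let $\lambda\to\infty$. This yields
\begin{equation}\label{t}
t=P_1+2P\beta_1'+P'\beta_1 .
\end{equation}
So $t$ is meromorphic in $\C$. Since $t=o(x^{-2})$, it is rational and
$O(x^{-3})$. By (\ref{gauge}), all solutions of $(\mathfrak E_t)$ are meromorphic
for large $\eta$. By (\ref{lg2}), $\psi$ is the normalized subdominant solution,
so the Stokes multiplier is $\widetilde T$. Finally, (\ref{t}) reads
$t\,dx/\sqrt P=P_1dx/\sqrt P+2\,d(\beta_1\sqrt P)$, which gives the last claim.
\end{proof}

\subsection{The sum rule}

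\begin{proof}[End of the proof of theorem \ref{thmC}]
Let $p$ be a pole of $t$. All solutions are meromorphic, so $p$ is a regular
singular point with integer exponents $-\nu_p$ and $\nu_p+1$ and no logarithm.
If $\nu_p$ were $0$, some solution would be holomorphic and nonzero at $p$, and
$t$ would be regular there. Thus $\nu_p\ge1$.

By (\ref{jost}), the limit in (\ref{sum}) equals
$I=\frac12\sum_eZ_{\gamma_e}\int_eU\,dz$. Cut the plane along one trajectory in
each strip, avoiding the poles of $t$. Each of the $d$ pieces is simply connected
and contains one zero of $P$. In each piece, let $z$ be the primitive of
$\sqrt P$ that vanishes at this zero. It is defined up to sign, so $zU\,dz$ is a
single-valued meromorphic form on the piece.

We integrate this form over the boundaries of the pieces, truncated by a large
circle. On the two sides of the cut $e$ the primitives differ by
$Z_{\gamma_e}/2$. Since $\im(\eta Z_{\gamma_e})>0$, the cuts contribute $-I$ in
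the limit. On the circle $zU\,dz\sim\frac m2U_\infty\,dx/x$, which contributes
$\pi imU_\infty$.

The terms of $U$ that do not contain $t$ give the residue $-5/24$ at each zero of
$P$. The remaining term $z\,t\,dx/\sqrt P$ has residue $\kappa_p\nu_p(\nu_p+1)$
at $p$. When $P(p)\ne0$ this uses the last claim of lemma \ref{cont}; when
$P(p)=0$ it follows from $z\sim\frac23(x-p)\sqrt P$. Therefore
$$I=\pi i\Bigl(\frac1m-\frac m4+\frac{5d}{12}\Bigr)
-2\pi i\sum_p\kappa_p\nu_p(\nu_p+1).$$
The bracket equals $d(d-1)/(6m)$, which proves (\ref{sum}). The same computation
applies to $t=0$. Conversely, if $c(\widetilde T)=d(d-1)/m$, then $t$ has no
pole, so $t=0$.
\end{proof}

The sum rule cannot be omitted; see \S\ref{weber}.

\section{Application to the integral equations}\label{s5}

We prove theorem \ref{thmA}. Let $(\chi_\mu)$ be a solution of (\ref{tba}), and
put $L_\mu=\log(1+e^{\chi_\mu})$. We write $X_\mu^0$ for the value of the cross
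ratio $X_\mu$ on the regular polygon, that is, for
$[j,k]=\sin\frac{(k-j)\pi}m/\sin\frac\pi m$.

\subsection{From the integral equations to the functional relation}

\begin{lem}\label{build}
There is a bootstrap solution $\widetilde T$ with $\widetilde J_e=\exp w_e$.
Moreover, each $\chi_\mu$ is a holomorphic function of $u=\eta^{2/m}$ near $u=0$,
and $\chi_\mu(0)$ is the real logarithm of $X_\mu^0$.
\end{lem}

\begin{proof}
The $L_\mu$ are bounded and decay exponentially. So $w$ is odd, and it is bounded
on every closed sector that avoids the rays. The second line of (\ref{tba})
continues $\chi_\mu$ to a sector around $\ell_\mu$, in which $e^{\chi_\mu}$ is
bounded. By Cauchy's estimates, $1+e^{\chi_\mu}$ stays in a compact subset of the
cut plane on a thinner sector. We may therefore rotate the rays of integration
slightly. It follows that $w$ continues from each WKB sector to a wider one,
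where it is bounded and satisfies
\begin{equation}\label{w1}
w(\eta)=\frac1{2\pi i\,\eta}\sum_\mu\mu\int_{\ell_\mu}L_\mu\,d\xi+o(1/\eta).
\end{equation}
Adjacent continuations are related by (\ref{jump}), with $e^{\chi_\mu}$ in place
of $X_\mu$.

In each widened sector we prescribe $\det(v_j,v_k)=e^{\eta\zeta_{jk}+w_e}$ on the
diagonals $e=(j,k)$, and $\det(v_j,v_k)=[j,k]$ on the sides. These nonzero
numbers determine $v_0,\dots,v_{m-1}$ up to $SL_2$, one triangle at a time. We
extend the sequence by (\ref{per}). Its cross ratios are then given by
(\ref{formula}).

By (\ref{mut}) and (\ref{jump}), the functions $\exp w_e$ satisfy
(\ref{ptolemy}), which is the Pl\"ucker identity. So the determinants
$[j,k]^\sim=\det(v_j,v_k)$ agree on the overlaps of adjacent sectors, and they
are holomorphic on $\LL$. The map $\eta\mapsto e^{i\pi}\eta$ shifts the labels by
one and changes the signs of both $w$ and the $\gamma_e$. Hence the $v_k$ satisfy
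(\ref{rec}) with $\widetilde T=[-1,1]^\sim$. Relation (\ref{func}) and the
classical limit hold by construction.

It remains to prove (\ref{zero}). By (\ref{per}), $\widetilde T/T$ is invariant
under $\eta\mapsto e^{i\pi m}\eta$. It is bounded near $0$, so it is holomorphic
in $u$ there. Hence $\widetilde T$ has a limit $2\cos\vartheta$, and
$[j,k]^\sim\to\sin((k-j)\vartheta)/\sin\vartheta$. The same argument shows that
the cross ratios $e^{\chi_\mu}$, and so the $\chi_\mu$, are holomorphic in $u$.

Since $[0,m]^\sim=0$, we may take $\vartheta=n\pi/m$ with $0<n<m$. All the limits
of brackets are then real, and so are the numbers $e^{\chi_\mu(0)}$. As
$1+e^{\chi_\mu(0)}$ is not on the cut, $L_\mu(0)$ is real. Letting $\eta\to0$ in
(\ref{tba}) gives $w(0)=\frac14\sum\pm\mu L_\mu(0)$, which is real. Thus
$\chi_\mu(0)$ is real, and the brackets of a triangulation have positive limits.
By the Pl\"ucker identity, $[0,k]^\sim$ has a positive limit for all $0<k<m$.
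This forces $n=1$.
\end{proof}

\subsection{The value of the sum rule}

The domain $\{\chi:e^\chi\notin(-\infty,-1]\}$ is simply connected. On it we
define
$$\mathcal R(\chi)=\frac12\int_{-\infty}^\chi
\Bigl(\log(1+e^s)-\frac{se^s}{1+e^s}\Bigr)ds .$$
For $X>0$ one has $\mathcal R(\log X)=\mathrm L(X/(1+X))$, where $\mathrm L$ is
the Rogers dilogarithm.

\begin{proof}[Proof of theorem \ref{thmA}]
Put $g_\mu(\eta)=\chi_\mu(\eta)-\eta Z_\mu$. By (\ref{tba}),
$$g_\mu(\eta)=\sum_\nu\int_{\ell_\nu}k_{\mu\nu}(\eta,\xi)L_\nu(\xi)\frac{d\xi}\xi,
\qquad k_{\mu\nu}(\eta,\xi)=-\frac{\langle\mu,\nu\rangle}{2\pi i}\,
\frac{\eta\xi}{\xi^2-\eta^2}.$$
This is a multiplicative convolution with an integrable kernel, and
$k_{\mu\nu}(\eta,\xi)=k_{\nu\mu}(\xi,\eta)$. By lemma \ref{build}, the $L_\mu$
have bounded variation. Differentiating the convolution and applying Fubini's
theorem, we get $\sum_\mu\int L_\mu\,dg_\mu=\sum_\mu\int g_\mu\,dL_\mu$. With an
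integration by parts, this gives
$$\sum_\mu Z_\mu\int_{\ell_\mu}L_\mu\,d\xi
=\frac12\sum_\mu\int_{\ell_\mu}(L_\mu\,d\chi_\mu-\chi_\mu\,dL_\mu)
=-\sum_\mu\mathcal R(\log X_\mu^0).$$
By (\ref{w1}) and lemma \ref{dilog} of the appendix,
$$c(\widetilde T)=\frac3{\pi^2}\sum_{\mu\in\mathcal S}\mathcal R(\log X_\mu^0)
=\frac{d(d-1)}{d+2}.$$
Theorem \ref{thmC} now gives $\widetilde T=T$, so $J_e=\exp w_e$. Since $w\to0$
at infinity, $w$ and the $\chi_\mu$ are uniquely determined.
\end{proof}

\section{A counterexample in large degree}\label{s6}

We look for a polynomial with a trajectory along which one solution decays at
both ends. We first build a model in the unit disc, with Dirichlet conditions. We
then show that adding $x^d$ to the potential imitates these conditions.

\subsection{A model in the disc}

\begin{lem}\label{model}
There are a simple analytic arc $\Gamma$ from $-1$ to $1$ and a function $V$,
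holomorphic near $\Gamma$, with the following properties. Apart from its ends,
$\Gamma$ lies in the open unit disc. One has $V\,dx^2>0$ along $\Gamma$, and
$V(1)=V(-1)>0$. The equation $y''=Vy$ has a nonzero solution that vanishes at
both ends of $\Gamma$.
\end{lem}

\begin{proof}
For $\theta$ near $\pi$, consider the double spiral
$$x(s)=s\,e^{i\theta(1-s^2)^2},\qquad-1\le s\le1 .$$
It is odd and $|x(s)|=|s|$, so it is simple. It is regular, with
$\dot x(\pm1)=1$ and $\dot x(0)=e^{i\theta}$. For $k$ near $2$ and
$\varepsilon>0$, define $V$ near this arc by
$$V(x(s))=\frac{\rho(s)}{\dot x(s)^2},\qquad
\rho(s)=\frac k{\varepsilon\sqrt\pi}\,e^{-s^2/\varepsilon^2}.$$
Then $V\,dx^2=\rho\,ds^2>0$. Along the arc the equation becomes
$$\frac{dy}{ds}=\dot x\,y',\qquad\frac{dy'}{ds}=\frac\rho{\dot x}\,y .$$
Take $y=0$ and $y'=1$ at $x=-1$. By Gronwall's inequality, $y$ and $y'$ are
bounded uniformly in $\varepsilon$. As $\varepsilon\to0$, $y$ tends to $x+1$ for
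$s\le0$, and $y'$ jumps by $ke^{-i\theta}$ at $s=0$. So the value of $y$ at $x=1$
tends to $2+ke^{-i\theta}$, uniformly in $(k,\theta)$. This limit is a local
diffeomorphism that vanishes at $(2,\pi)$. By the stability of the Brouwer
degree, for small $\varepsilon$ we have $y(1)=0$ for some nearby $(k,\theta)$.
\end{proof}

\subsection{The effect of a high power}

\begin{lem}\label{wall}
For every $q>0$ there is $\delta>0$ with the following property. Let $V$ range
over a compact set of polynomials of bounded degree with $|V(1)-q|\le\delta$, and
let $P=V+x^d$. Then, uniformly in $V$ as $d\to\infty$:
\begin{enumerate}
\item the solution of $y''=Py$ that decays at $+\infty$ satisfies
$y(1)/y'(1)\to0$;
\item there is a trajectory of $P\,dx^2$, depending continuously on $V$, which at
one end tends to infinity in the direction of the positive axis. In the other
direction it converges to the trajectory of $V\,dx^2$ that enters the disc at
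$1$, as long as the latter stays in the open disc and avoids the zeros of $V$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Fix a small $\varepsilon>0$. We have $\re P\ge-C$ on $[1,1+\varepsilon]$, and
for large $d$ we have $\re P\ge\varepsilon^{-2}$ on $[1+\varepsilon,\infty)$. Put
$$E=\int_1^{1+\varepsilon}|y'|^2dx+\varepsilon^{-1}|y(1+\varepsilon)|^2 .$$
Then $|y|^2\le2\varepsilon E$ on $[1,1+\varepsilon]$. Hence
$$-\re(y'\bar y)(1)=\int_1^\infty\bigl(|y'|^2+\re P\,|y|^2\bigr)dx
\ge(1-2C\varepsilon^2)E\ge\frac{|y(1)|^2}{4\varepsilon},$$
so that $|y(1)|\le4\varepsilon|y'(1)|$.

2. Put $x=e^{v/m}$ and $g=x^2V(x)$. Then $P\,dx^2=m^{-2}(g+e^v)\,dv^2$. Choose
$K>0$ with $e^K>10q$ and $e^{-K}<q/10$, and follow the trajectory through $v=K$.

For large $d$ we have $|g|\le|e^v|/4$ in the half-strip $\re v\ge K$,
$|\im v|\le\pi/2$. There the trajectories move to the right with direction
$-\frac12\arg(g+e^v)$, which points inwards on both horizontal sides. So our
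trajectory stays in the half-strip, and it tends to infinity in the required
direction.

Now follow it to the left. On compact sets of $v$, $g$ tends to $V(1)$. The real
axis is a trajectory of $(q+e^v)\,dv^2$ and contains no zero. So, for small
$\delta$ and large $d$, our trajectory reaches $\re v=-K$ with $|\im v|\le1$.
From there on we have $|g+e^v-q|\le q/5$, as long as $x$ stays in a fixed small
neighbourhood of $1$. The trajectory therefore keeps moving left, with slope less
than $1$ in absolute value. In the $x$-plane it starts at distance $O(1/d)$ from
$1$ and enters the disc nontangentially. Since $P\to V$ locally uniformly in the
open disc, the convergence follows.
\end{proof}

The substitution $x\mapsto px$ with $p^m=1$ turns $P\,dx^2$ into
$(p^2V(px)+x^d)\,dx^2$. So the lemma also applies at any $m$-th root of unity $p$
at which $p^2V(p)$ is close to $q$.

\subsection{Proof of theorem \ref{thmB}}

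\emph{Step 1: the model is stable.} Take $\Gamma$, $V$ and $y$ from lemma
\ref{model}. For a function $\widehat V$ near $V$, let $D(\widehat V)$ be the
value at $1$ of the solution with Cauchy data $(0,1)$ at $-1$. Let
$M(\widehat V)=\im\int_\Gamma\widehat V^{1/2}dx$. Both vanish at $V$.

Their variations at $V$ are nonzero multiples of $\int_\Gamma y^2\,\delta V\,dx$
and of $\im\int_\Gamma V^{-1/2}\delta V\,dx$. The two integrals are linearly
independent functionals of the polynomial $\delta V$, because polynomials are
dense in $C(\Gamma)$ and $y^2\sqrt V$ is not constant. So there are polynomials
$A_1,A_2$ such that the map
$$\C\times\R\ni(\sigma,\tau)\longmapsto(D,M)(V+\sigma A_1+\tau A_2)\in\C\times\R$$
is a local diffeomorphism at $0$. On a small closed ball $B$ centred at $0$,
every continuous map close enough to this one has a zero.

By Runge's theorem, we replace $V$ by a polynomial which is very close to it on a
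neighbourhood of $\Gamma$. We take $B$ small and the approximation close. Then,
for all $(\sigma,\tau)\in B$, the trajectories that enter the disc at $\pm1$
follow $\Gamma$ inside the disc. They meet a fixed short transversal through $0$
at points $x_\pm$, and $M=\im\int_{x_-}^{x_+}\widehat V^{1/2}dx$.

\emph{Step 2: adding $x^d$.} Put $P=V+\sigma A_1+\tau A_2+x^d$ and $\eta=1$. Let
$k=\lfloor m/2\rfloor$ and $p=e^{-2\pi ik/m}$, so that $p\to-1$. We apply lemma
\ref{wall} at $1$ and at $p$, which lie in the directions $0$ and $k$.

Let $D_d$ be the Wronskian of the solutions subdominant in the directions $k$ and
$0$, normalized to have derivative $1$ at $p$ and at $1$ respectively. On each
radius of the disc, $x^d\to0$ in $L^1$. So part 1 of the lemma gives $D_d\to D$.

The two trajectories of part 2 meet the transversal at points $x_{\pm,d}$. Let
$M_d$ be the imaginary part of the integral of $\sqrt P$ from $x_{-,d}$ to
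$x_{+,d}$. Then $M_d\to M$, and $M_d=0$ exactly when the two points coincide.

Both limits are uniform on $B$. So for every large $d$ there is a parameter with
$D_d=M_d=0$. For the corresponding polynomial, one trajectory joins the
directions $0$ and $k$, and yet $[0,k]=0$ at $\eta=1$.

\emph{Step 3: an open set.} A trajectory with both ends at infinity persists,
with the same end directions, under small changes of $P$ and $\eta$. By Bakken's
theorem \cite{Ba}, the map that sends $(a_2,\dots,a_d)$ to the configuration of
the $m$ subdominant lines modulo $PGL_2$ is a local biholomorphism. After a small
perturbation we may therefore assume that the lines $0$ and $k$ are the only two
that coincide at $\eta=1$.

By (\ref{zero}), $[0,k]$ does not vanish identically in $\eta$. So for every
nearby polynomial it has a zero $\eta_*$ near $1$, at which no other two lines
coincide. Take the nearby polynomial generic. Then $\eta_*$ lies in a closed WKB
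sector for which $e=(0,k)$ is a diagonal, and $J_e(\eta_*)=0$. If $f$ is another
diagonal in a triangle adjacent to $e$, then $X_f$ has a zero or a pole at
$\eta_*$.

Suppose that (\ref{tba}) held with continuous logarithms. Its second line would
make them analytic along the rays. Then $w$ would continue holomorphically to
$\eta_*$, and (\ref{formula}) would make $X_f(\eta_*)$ finite and nonzero. This
proves assertion 1. Assertion 2 follows from theorem \ref{thmA}, because
$J_e(\eta_*)=0$. \qed

\appendix

\section{Computations with special functions}

\subsection{A dilogarithm identity}

The invariance under wall-crossing used below is familiar in the TBA literature;
compare \cite{IMS}.

\begin{lem}\label{dilog}
For every generic $P$,
$$\sum_{\mu\in\mathcal S/\pm}\mathrm L\Bigl(\frac{X_\mu^0}{1+X_\mu^0}\Bigr)
=\frac{\pi^2}6\,\frac{d(d-1)}{d+2}.$$
\end{lem}

\begin{proof}
The sum is constant on each chamber, and the space of polynomials with simple
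zeros is connected. The saddle connections for a given $\eta$ form a forest, so
their classes are linearly independent. Since periods are local coordinates, any
two chambers can be joined by a path that crosses only walls on which exactly two
saddle connections $\mu,\nu$ with a common endpoint become parallel.

Say $\langle\mu,\nu\rangle=1$. Across such a wall, the two flips $\mu,\nu$ in a
pentagon are replaced by the three flips $\nu,\mu+\nu,\mu$ \cite{GMN}. Let $X$
and $Y$ be the cross ratios of the diagonals of classes $\mu$ and $\nu$ before
these flips. By the Pl\"ucker identity, the values of $X^0$ in the two sequences
are
$$X,\quad Y(1+X)\qquad\text{and}\qquad Y,\quad\frac{XY}{1+Y},\quad\frac X{1+Y+XY}.$$
The two contributions agree by the five-term relation
$$\mathrm L(r)+\mathrm L(s)=\mathrm L\Bigl(\frac{s-rs}{1-rs}\Bigr)+\mathrm L(rs)
+\mathrm L\Bigl(\frac{r-rs}{1-rs}\Bigr),$$
applied to $r=X/(1+X)$ and $s=Y(1+X)/(1+Y+XY)$.

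We may therefore assume that the zeros of $P$ are real. The saddle connections
are then the $d-1$ segments between consecutive zeros. For the $k$-th segment,
the two sides of the quadrilateral that run along it are sides of the $m$-gon.
The other two cut off $k-1$ and $d-k-1$ zeros. Thus
\begin{equation}\label{minimal}
X_k^0=\frac{\sin\frac{k\pi}m\,\sin\frac{(k+2)\pi}m}{\sin^2\frac\pi m},\qquad
1+X_k^0=\frac{\sin^2\frac{(k+1)\pi}m}{\sin^2\frac\pi m}.
\end{equation}
We conclude with $\mathrm L(r)+\mathrm L(1-r)=\pi^2/6$ and the classical identity
(see \cite{Ki})
$$\sum_{k=2}^{m-2}\mathrm L\Bigl(\frac{\sin^2(\pi/m)}{\sin^2(k\pi/m)}\Bigr)
=\frac{\pi^2}6\,\frac{2(m-3)}m .$$
\end{proof}

\subsection{Example: the Weber equation}\label{weber}

Let $P=x^2+1$. Then $T(\eta)T(e^{i\pi}\eta)=1+e^{i\pi\eta}$, and $T$ vanishes
above $\eta=1,3,5,\dots$. The function
$$r(\eta)=\frac{(\eta+1)(\eta+3)}{(\eta-1)(\eta-3)}$$
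satisfies $r(\eta)r(-\eta)=1$ and $r(0)=r(\infty)=1$. Hence $rT$ is a bootstrap
solution different from $T$. For $\re\eta>0$ the only diagonal is $e=(0,2)$, with
$Z_{\gamma_e}=i\pi$, and its Jost function is multiplied by
$r(-\eta)=1-8/\eta+\cdots$. Thus $c(rT)=\frac12-48$. So the functional relation,
the value at $0$ and the classical limit do not by themselves determine the
Stokes multiplier.

\end{document}
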